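\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{fact}[subsection]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\HZ}{H\bZ}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
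\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Mfg}{\cM_{\mathrm{fg}}}
\newcommand{\Mell}{\cM_{\mathrm{ell}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Cc}{\check{C}}
\newcommand{\Wb}{\overline{W}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\hocolim}{hocolim}

\begin{document}

\title{Gluing homology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Landweber exact homology theories cannot be represented
functorially by spectra, even if no multiplication is required: for each
non-rational theory this already fails on the Zariski site of a smooth
projective scheme. More generally, a homology theory tensored with the
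structure sheaf comes from a presheaf of spectra on every smooth projective
scheme over a ring $\bZ[1/e]$ if and only if it is a sum of ordinary homology
theories.
\end{abstract}

\maketitle
\setcounter{section}{-1}

%
%
\section{Introduction}

Algebra often produces homology theories in families. To take global sections
of such a family one needs a diagram of spectra representing it, and Brown
representability does not supply one. Here are three instances of the
resulting question:

\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item Landweber's exact functor theorem defines a presheaf of homology theories
on the affine schemes flat over the moduli stack $\Mfg$ of formal groups. Does
it come from a presheaf of spectra? If not, does it at least do so on the
Zariski site of each scheme flat over $\Mfg$?
\item On the \'etale site of the moduli stack $\Mell$ of elliptic curves it
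does, by the theorem of Goerss, Hopkins and Miller. If one gives up the ring
structures, can the \'etale site be enlarged to the smooth site?
\item Can the structure sheaf of a smooth scheme over $\bZ$ always be lifted to
a sheaf of flat modules over the sphere spectrum, or at least over $MU$?
\end{enumerate}

Each of these contains the following problem. Let $E$ be a spectrum and $Y$ a
scheme flat over $\bZ$. Then
\[
U\longmapsto E_{\ast}(-)\otimes\cO_{Y}(U)
\]
is a presheaf of homology theories on the affine open subsets of $Y$. We say
that $E$ \emph{glues over} $Y$ if it is represented by a presheaf of spectra
(Definition \ref{dreal}). Wedges of Eilenberg--Mac~Lane spectra glue over
every $Y$. We prove that no other spectra do:

\begin{tha}
A spectrum glues over every smooth projective $\bZ[1/e]$-scheme, for all
$e\geq 1$, if and only if it is a wedge of suspensions of Eilenberg--Mac~Lane
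spectra.
\end{tha}

No connectivity or finiteness hypothesis is needed. For Landweber exact
theories, one scheme for each prime suffices:

\begin{thb}
For each prime $p$ there are an integer $e$ prime to $p$ and a smooth
projective $\bZ[1/e]$-scheme $Y_{p}$ with the following property. If
$\Spec R\to\Mfg$ is flat and $p$ is not invertible in $R$, then the presheaf of
Landweber exact homology theories on the affine open subsets of
$Y_{p}\times\Spec R$ is not represented by any presheaf of spectra.
\end{thb}

See Theorems \ref{tgem} and \ref{tland}. Thus all the questions above have
negative answers. Moreover, the Landweber exact theories on the smooth site of
an algebraic stack flat over $\Mfg$ can be represented by a presheaf of spectra
only when the stack is defined over $\bQ$ (Corollary \ref{csite}).

\subsection{Related work}
The presheaf in (a) comes from \cite{La}; by \cite{HS} it takes values in ring
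objects of the stable homotopy category. Goerss's \emph{realization problem}
\cite{Go} asks for which flat families it lifts to $E_{\infty}$ ring spectra.
The main positive answers are the theorem of Goerss, Hopkins and Miller
\cite{DFHH} and Lurie's theorem on $p$-divisible groups (see \cite[\S 4]{Go}).
Goerss expected a negative answer for $\Mfg$ itself. Mathew and Meier
\cite[\S 2]{MM} point out that Landweber's construction provides no coherent
homotopies, and for this reason does not extend to non-affine schemes. Theorem B
shows that in general no choice of such homotopies exists.

The earlier negative results on this problem that we know of are
multiplicative. Power operations forbid $E_{\infty}$ structures on certain
Landweber exact spectra, such as $K$-theory with a primitive $p$-th root of
unity adjoined for odd $p$ (see \cite{De}), or $BP$ at the prime $2$
\cite{Lw}. They also obstruct lifts of schemes to spectral schemes over the
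sphere; see \cite[Prop.~9.1]{BT} and \cite{Sz}. These arguments do not exclude
a presheaf of underlying spectra. Salch \cite{Sa} proves a non-realizability
result without multiplications, but it concerns single spectra, associated to
formal modules.

The question of when a homotopy commutative diagram can be made strict is
studied in general in \cite{DKS}. The closest precedent for Theorem A is
Carlsson's negative solution of Steenrod's problem on equivariant Moore spaces
\cite{Ca}, where the diagram is a group action.

Our proof draws on three known ideas. The first is that a product-preserving
functor on finitely generated free abelian groups takes values in products of
Eilenberg--Mac~Lane spaces (cf.\ \cite{Ba}). Proposition \ref{ptest} is a
version of this for a finite poset. On the whole flat site the principle can be
applied directly, to split square-zero extensions, but a Zariski site contains
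no such maps. To make up for this we use Klyachko's toric vector bundles
\cite{Kl}, and the approximation of quotient stacks by smooth projective
schemes, which goes back to Godeaux and Serre (cf.\ \cite{ABM}).

\subsection{Notation and conventions}
We write $\Sp$ for the $\infty$-category of spectra and $\bS$ for the sphere
spectrum. A strictly commuting diagram in any model category of spectra
determines a functor to $\Sp$, so our non-existence results apply to strict
diagrams as well. For spectra $E$ and $F$ we set $E_{t}(F):=\pi_{t}(E\wedge F)$.
The Postnikov truncations are denoted by $\tau_{\geq j}$ and $\tau_{\leq j}$,
and $\tau_{[i,j]}:=\tau_{\leq j}\tau_{\geq i}$. A spectrum is
\emph{$j$-connective} if its homotopy vanishes below degree $j$.

A \emph{GEM} is a wedge of suspensions of Eilenberg--Mac~Lane spectra. A
\emph{lattice} is a finitely generated free abelian group. Unadorned tensor
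products are taken over $\bZ$. For an abelian group $A$ and a scheme $Y$, the
quasi-coherent sheaf $A\otimes\cO_{Y}$ has sections $A\otimes\cO_{Y}(U)$ over
each affine open set $U$. All \v{C}ech complexes are alternating.

\subsection{Organization}
Section \ref{creal} defines realizations and shows that they pass to Postnikov
sections. Section \ref{ctest} constructs a finite diagram of lattices which
detects $k$-invariants in a given range. In Section \ref{cgeom} we find such
diagrams in the coherent cohomology of open subsets of a smooth projective
scheme. These results are combined in Section \ref{cglue} to prove Theorem A.
Section \ref{capp} treats the three questions above.

%
%
\section{Realizations and Postnikov sections}
\label{creal}

\begin{defn}\label{dreal}
Let $E$ be a spectrum, and $M$ a functor from a small category $\cC$ to
torsion-free abelian groups. A \emph{realization} of $E\otimes M$ is a functor
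$\cE:\cC\to\Sp$, together with isomorphisms
\[
\cE(i)_{0}(F)\cong E_{0}(F)\otimes M(i)
\]
which are natural in $i\in\cC$ and in the object $F$ of the homotopy category
of finite spectra.

If $Y$ is a scheme flat over $\bZ$, we say that $E$ \emph{glues over} $Y$ if
$E\otimes\cO_{Y}$ has a realization on the opposite of the poset of affine open
subsets of $Y$.
\end{defn}

By suspending $F$ we obtain such isomorphisms in every degree. For the same
reason, $\Sigma^{j}\cE$ realizes $(\Sigma^{j}E)\otimes M$.

\begin{example}\label{egem}
If $E$ is a GEM, then it admits an $\HZ$-module structure, and
$i\mapsto E\wedge_{\HZ}HM(i)$ realizes $E\otimes M$, because each $M(i)$ is
flat.
\end{example}

To truncate realizations, we need to recover the homology theories of the
Postnikov sections of a spectrum from its own homology theory.

\begin{lemma}\label{ltrunc}
Let $X$ be a spectrum and $F$ a finite CW spectrum with skeleta $F^{j}$. There
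are isomorphisms
\begin{align*}
(\tau_{\geq 0}X)_{0}(F)&\cong\Image\bigl(X_{0}(F^{0})\to X_{0}(F^{1})\bigr),\\
(\tau_{\leq 0}X)_{0}(F)&\cong
\Image\bigl(X_{0}(F/F^{-2})\to X_{0}(F/F^{-1})\bigr),
\end{align*}
natural in $X$ and for cellular maps of $F$.
\end{lemma}

\begin{proof}
Let $X':=\tau_{\geq 0}X$. Since $X'\wedge F/F^{j}$ is $(j+1)$-connective, the
map $X'_{0}(F^{j})\to X'_{0}(F)$ is onto for $j=0$ and bijective for $j=1$.
Since $\tau_{\leq -1}X\wedge F^{j}$ has no homotopy above degree $j-1$, the map
$X'_{0}(F^{j})\to X_{0}(F^{j})$ is bijective for $j=0$ and injective for $j=1$.
This gives the first formula.

Now let $X'':=\tau_{\leq 0}X$. Since $X''\wedge F^{j}$ has no homotopy above
degree $j$, the map $X''_{0}(F)\to X''_{0}(F/F^{j})$ is bijective for $j=-2$ and
injective for $j=-1$. Since $\tau_{\geq 1}X\wedge F/F^{j}$ is
$(j+2)$-connective, the map $X_{0}(F/F^{j})\to X''_{0}(F/F^{j})$ is onto for
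$j=-2$ and bijective for $j=-1$. This gives the second.
\end{proof}

\begin{cor}\label{ctrunc}
If $\cE$ realizes $E\otimes M$, then $\tau_{\geq j}\cE$ realizes
$(\tau_{\geq j}E)\otimes M$, and $\tau_{\leq j}\cE$ realizes
$(\tau_{\leq j}E)\otimes M$.
\end{cor}

\begin{proof}
After a shift we may assume $j=0$. Apply Lemma \ref{ltrunc} to $\cE(i)$ and to
$E$, noting that $-\otimes M(i)$ preserves images. The resulting isomorphisms
are natural in $i$ and for cellular maps of $F$. Every homotopy class of maps
has a cellular representative.
\end{proof}

\begin{lemma}\label{lmiddle}
If $F$ is a finite spectrum with cells in dimensions $0,\dotsc,w$, then for any
spectrum $X$ the natural maps
\[
X_{w}(F)\longleftarrow(\tau_{\geq 0}X)_{w}(F)\longrightarrow
(\tau_{[0,w]}X)_{w}(F)
\]
are isomorphisms.
\end{lemma}

\begin{proof}
The spectrum $\tau_{\leq -1}X\wedge F$ has no homotopy above degree $w-1$, and
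$\tau_{\geq w+1}X\wedge F$ is $(w+1)$-connective.
\end{proof}

We shall detect $k$-invariants by means of the following maps:

\begin{defn}\label{dnull}
A map $f:F\to F'$ of finite spectra is \emph{homologically null} if the
composite $F\to F'\to\HZ\wedge F'$ is nullhomotopic; equivalently, if
$\HZ\wedge f$ is null as a map of $\HZ$-modules.
\end{defn}

\begin{fact}\label{fnull}
(i) If $f$ is homologically null and the spectrum $X$ is a retract of an
$\HZ$-module, then $X_{\ast}(f)=0$.

(ii) For any spectrum $E$ and finite spectrum $F'$, each element in the kernel
of the Hurewicz map $E_{t}(F')\to(\HZ\wedge E)_{t}(F')$ is in the image of
$E_{t}(f)$ for some homologically null $f:F\to F'$.
\end{fact}

\begin{proof}
For (i), if $N$ is an $\HZ$-module then $N\wedge f=N\wedge_{\HZ}(\HZ\wedge f)$
is null. For (ii), let $I$ be the fiber of the unit $\bS\to\HZ$. The given
element comes from $E_{t}(I\wedge F')$, and hence from $E_{t}(F)$ for a finite
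subspectrum $F$ of a CW model of $I\wedge F'$. The composite
$F\to I\wedge F'\to F'$ is homologically null.
\end{proof}

%
%
\section{A finite test diagram}
\label{ctest}

Fix $w\geq 0$. We construct a diagram of lattices on a finite poset whose
tensor product with a graded group in degrees $0,\dotsc,w$ can be the homotopy
of a diagram of spectra only if certain $k$-invariants vanish.

\subsection{Construction of the diagram}\label{sdiag}
Let $k:=w+3$. The space $K(\bZ,k)$ has a CW model with finite skeleta and with
$k$-skeleton $S^{k}$. We may therefore choose a finite simplicial complex $K$, a
subcomplex $K_{0}\simeq S^{k}$, and a $(k+w+1)$-connected map $K\to K(\bZ,k)$
which restricts to a generator of $H^{k}(K_{0};\bZ)$. Note that $K$ is
$(k-1)$-connected. Represent this map by a simplicial cocycle, viewed as a chain
map $z:C_{\ast}(K)\to\bZ[k]$, where $\bZ[k]$ is $\bZ$ placed in degree $k$. Let
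$n:=\dim K\geq k$, and choose a vertex $v$ of $K_{0}$ as base point.

Let $\cK_{0}\subseteq\cK$ be the posets of nonempty simplices of $K_{0}$ and
$K$, ordered by inclusion. Let $\cK^{+}$ be $\cK$ with a greatest element
$\infty$ adjoined. Define a diagram $D$ of chain complexes on $\cK^{+}$ by
\[
D(\sigma):=C_{\ast}(\sigma),\qquad D(\infty):=\bZ[k].
\]
Here $C_{\ast}(\sigma)$ is the simplicial chain complex of the closed simplex
$\sigma$, and the maps are the inclusions and the restrictions of $z$.

Let $\square$ be the poset of subsets of $\{1,\dotsc,n\}$ under reverse
inclusion. Write $a_{j}:=\{1,\dotsc,j\}$, so that $a_{0}=\emptyset$ is the
terminal vertex. A chain complex $C$ in degrees $0,\dotsc,n$ determines a
diagram on $\square$, with $C_{j}$ at $a_{j}$ and $0$ at the other vertices. The
arrow $a_{j}\to a_{j-1}$ is sent to the differential, and all other
non-identity arrows are sent to zero. This is a functor because
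$\partial^{2}=0$.

Applying this to $D$, we obtain a diagram $M$ of lattices on the finite poset
\[
P:=\cK^{+}\times\square .
\]
At $y_{0}:=(v,\emptyset)$ we have $M(y_{0})=\bZ$.

\begin{prop}\label{ptest}
Let $A_{t}$ be abelian groups, with $A_{t}=0$ unless $0\leq t\leq w$. If
$X:P\to\Sp$ is a functor with $\pi_{t}X\cong A_{t}\otimes M$ as diagrams for all
$t$, then $X(y_{0})$ is a retract of an $\HZ$-module.
\end{prop}

\begin{proof}
The total cofiber of a cube $N:\square\to\Sp$ has a natural finite filtration.
It yields a spectral sequence with
\begin{equation}\label{ecube}
E^{1}_{j,t}=\bigoplus_{|a|=j}\pi_{t}N(a),
\end{equation}
converging to $\pi_{j+t}$ of the total cofiber, in which $d^{1}$ is the
alternating sum of the edge maps.

For $\sigma\in\cK^{+}$ let $T(\sigma)$ be the total cofiber of $X(\sigma,-)$.
Its spectral sequence has $E^{2}_{j,t}=H_{j}(A_{t}\otimes D(\sigma))$. For
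$\sigma\in\cK$ this is $A_{t}$, concentrated in the column $j=0$, and
inclusions of simplices induce isomorphisms. So $T$ takes every arrow of $\cK$
to an equivalence. We have $T(v)\simeq X(y_{0})$, since the other vertices of
the cube $X(v,-)$ are contractible; call this spectrum $T_{0}$. The homotopy of
$T(\infty)$ lies in degrees $k,\dotsc,k+w$.

We claim that the map
\begin{equation}\label{esphere}
\hocolim_{\cK_{0}}T\longrightarrow T(\infty)
\end{equation}
is an isomorphism on $\pi_{i}$ for $i\geq k$. Its source is the total cofiber of
the cube $N(a):=\hocolim_{\sigma\in\cK_{0}}X(\sigma,a)$. The diagram
$\sigma\mapsto A_{t}\otimes C_{j}(\sigma)$ on $\cK_{0}$ is a direct sum, over
the $j$-simplices $\rho$ of $K_{0}$, of the left Kan extensions of $A_{t}$ from
$\{\rho\}$. Its higher derived colimits therefore vanish, and its colimit is
$A_{t}\otimes C_{j}(K_{0})$. By the spectral sequence of a homotopy colimit
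\cite[XII, \S 5]{BK}, we get $\pi_{t}N(a_{j})=A_{t}\otimes C_{j}(K_{0})$, while
$N$ is contractible at the other vertices.

Thus \eqref{ecube} for $N$ has $E^{2}_{j,t}=H_{j}(K_{0};A_{t})$, concentrated in
the columns $j=0$ and $j=k$. There are no further differentials, since
$k-1>w$, and the column $j=0$ contributes only in degrees at most $w$. On the
column $j=k$ the map \eqref{esphere} is induced by $z$, so it is an
isomorphism. This proves the claim.

Since $T$ inverts the arrows of $\cK$, its restriction to $\cK$ is classified by
a map from $|\cK|\cong K$ to $B\Aut(T_{0})$. Now $[\Sigma^{i}T_{0},T_{0}]=0$
for $i>w$, so $B\Aut(T_{0})$ has no homotopy above degree $w+1$. As $K$ is
$(w+2)$-connected, the classifying map is null. Hence the restriction of $T$ to
$\cK$ is equivalent to a constant diagram, and \eqref{esphere} factors as
\[
T_{0}\wedge(K_{0})_{+}\longrightarrow T_{0}\wedge K_{+}\longrightarrow
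T(\infty).
\]
Splitting off the base point, we obtain maps
$T_{0}\wedge K_{0}\to T_{0}\wedge K\to T(\infty)$. By the claim, their composite
is an equivalence.

So $T_{0}$ is a retract of $T_{0}\wedge\Sigma^{-k}\Sigma^{\infty}K$, and
therefore also of its truncation $\tau_{\leq w}$. The choice of $K$ and the
Freudenthal theorem show that $\Sigma^{-k}\Sigma^{\infty}K\to\HZ$ is
$(w+1)$-connected. Since $T_{0}$ is $0$-connective, this truncation is
equivalent to $\tau_{\leq w}(T_{0}\wedge\HZ)$, which is an $\HZ$-module.
\end{proof}

The geometric construction in the next section produces only diagrams of
inclusions, so we present $M$ as a quotient of two of these.

\begin{defn}\label{darr}
An \emph{arrangement} indexed by a finite poset $Q$ consists of a lattice $V$
and direct summands $V_{x}\subseteq V$ $(x\in Q)$, such that
$V_{x}\subseteq V_{x'}$ whenever $x\leq x'$.
\end{defn}

\begin{lemma}\label{larr}
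There is an arrangement indexed by $P\times\{0<1\}$, with short exact sequences
\[
0\to V_{(y,0)}\to V_{(y,1)}\to M(y)\to 0
\]
which are natural in $y\in P$.
\end{lemma}

\begin{proof}
Let $V:=\bigoplus_{y'\in P}M(y')$ and $V_{(y,1)}:=\bigoplus_{y'\leq y}M(y')$.
The maps of the diagram $M$ define a natural surjection $V_{(y,1)}\to M(y)$. Its
kernel $V_{(y,0)}$ is a direct summand, since $M(y)$ is free.
\end{proof}

%
%
\section{Arrangements and coherent cohomology}
\label{cgeom}

This section contains no homotopy theory. We show that any arrangement occurs in
one degree of the cohomology of a structure sheaf over a system of open sets,
with the cohomology vanishing in as many neighboring degrees as we wish.

\subsection{Enlarging the poset}\label{sbool}
Let $(V_{x})_{x\in Q}$ be an arrangement, where $Q$ has $m\geq 1$ elements. Let
$J:=Q\amalg\{\ast\}$, and let $\hat{Q}$ be the poset of nonempty proper subsets
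of $J$. For $b\in\hat{Q}$, let $V_{b}$ be the smallest direct summand of $V$
containing $V_{x}$ for all $x\in b\cap Q$. This is an arrangement indexed by
$\hat{Q}$. It restricts to the given one along the order-preserving map
$x\mapsto\{x'\in Q: x'\leq x\}$, so we work with $\hat{Q}$ from now on.

Let $\nu$ be the number of chains in $\hat{Q}$. Choose an integer $d\geq 1$, and
set
\[
e:=d+3,\qquad\Lambda:=\bZ[1/e].
\]
All schemes in this section, and their products, are over $\Lambda$. Note that
$m$ and $\nu$ do not depend on $d$.

\subsection{A toric vector bundle}\label{storic}
For $b\in\hat{Q}$, let $\rho_{b}$ be the class of the characteristic function of
$b$ in $\bZ^{J}/\bZ(1,\dotsc,1)$. Let $\Xi\cong\bZ^{m}$ be the dual lattice. As
$\gamma$ ranges over the chains in $\hat{Q}$, including the empty one, the cones
spanned by $\{\rho_{b}\}_{b\in\gamma}$ form the normal fan of the permutohedron.
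Each set $\{\rho_{b}\}_{b\in\gamma}$ is part of a basis. The associated toric
scheme $B$ is therefore smooth and projective (see \cite{Ful}; the construction
is valid over any base ring). It has an action of the split torus $\bT$ with
character lattice $\Xi$, and is covered by the affine charts
\[
B_{\gamma}:=\Spec\Lambda\bigl[\chi^{u}:\ u\in\Xi,\
\langle u,\rho_{b}\rangle\geq 0\text{ for all }b\in\gamma\bigr],
\]
with $B_{\gamma}\cap B_{\gamma'}=B_{\gamma\cap\gamma'}$.

Following \cite{Kl}, let $V_{b}(i)$ be $0$ for $i<0$, $V_{b}$ for $i=0$, and $V$
for $i>0$. Define $\Xi$-graded submodules of $V\otimes\Lambda[\Xi]$ by
\[
\cV(B_{\gamma}):=\bigoplus_{u\in\Xi}\
\Bigl(\,\bigcap_{b\in\gamma}V_{b}(\langle u,\rho_{b}\rangle)\Bigr)
\otimes\Lambda\chi^{u},
\]
where the empty intersection is $V$.

\begin{lemma}\label{lbundle}
These modules are the sections of a $\bT$-equivariant vector bundle $\cV$ on
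$B$. If $b$ is the least element of $\gamma$, the part of $\cV(B_{\gamma})$ of
weight $0$ is $V_{b}\otimes\Lambda$.
\end{lemma}

\begin{proof}
Fix a chain $\gamma$. The $V_{b}$ with $b\in\gamma$ form a flag of direct
summands, so $V$ has a basis $\{v_{i}\}$ such that each of them is spanned by a
subset of the basis. Choose $u_{i}\in\Xi$ so that, for $b\in\gamma$, the number
$\langle u_{i},\rho_{b}\rangle$ is $0$ if $v_{i}\in V_{b}$ and $1$ otherwise.
Then $V_{b}(\langle u,\rho_{b}\rangle)$ is spanned by those $v_{i}$ for which
$\langle u-u_{i},\rho_{b}\rangle\geq 0$.

It follows that for every $\gamma'\subseteq\gamma$ the module
$\cV(B_{\gamma'})$ is free over $\cO(B_{\gamma'})$ on the same elements
$v_{i}\otimes\chi^{u_{i}}$. So the modules glue to a vector bundle, and the
gradings make it equivariant. The last statement is clear from the definition.
\end{proof}

Let
\[
W:=\Spec_{B}(\Sym\cV)\ \subseteq\ \Wb:=\Proj_{B}\Sym(\cV\oplus\cO_{B}).
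\]
The scheme $\Wb$ is smooth and contains $W$ as an open subset. The torus
$G:=\bT\times\bG_{m}$ acts on both, with the second factor giving
$\Sym^{k}\cV$ weight $k$. We write characters of $G$ as
$\lambda=(u,k)\in\bZ^{m}\times\bZ$. Let $W_{\gamma}$ be the part of $W$ over
$B_{\gamma}$; it is affine and $G$-stable.

For $b\in\hat{Q}$, let $W^{b}$ be the union of the $W_{\gamma}$ over all chains
$\gamma$ with least element $b$. If $b\subseteq b'$ and $\gamma'$ has least
element $b'$, then $W_{\gamma'}\subseteq W_{\gamma'\cup\{b\}}$. Hence
$W^{b}\supseteq W^{b'}$. Let $\Cc(b)=\bigoplus_{\lambda}\Cc(b)_{\lambda}$ be the
\v{C}ech complex of the structure sheaf for this cover of $W^{b}$, decomposed by
weight.

\begin{lemma}\label{lcech}
Each $\Cc(b)_{\lambda}$ is concentrated in degrees $0,\dotsc,\nu$, and vanishes
if $k<0$. For $\lambda=(0,1)$ and any abelian group $A$, the cohomology of
$A\otimes\Cc(b)_{\lambda}$ is $A\otimes\Lambda\otimes V_{b}$, concentrated in
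degree $0$.
\end{lemma}

\begin{proof}
The first statement is clear. An intersection of chains with least element $b$
again has least element $b$. So by Lemma \ref{lbundle}, $\Cc(b)_{(0,1)}$ is the
cochain complex of a simplex with constant coefficients
$V_{b}\otimes\Lambda$.
\end{proof}

\subsection{Separating the weights}\label{sbase}
A presheaf of spectra need not respect the decomposition by weight. We shall
therefore move the weight $(0,1)$ to a cohomological degree far from all the
others, by twisting over a suitable base.

Let $Z\subset\bP^{d+1}$ be the Fermat hypersurface of degree $e=d+3$. It is
smooth, because $e$ is invertible in $\Lambda$. Set
\[
S:=(\bP^{3d}\times\bP^{3d})^{m}\times Z\times\bP^{d}.
\]
For $\lambda=(u,k)$, consider the line bundle
\[
L^{\lambda}:=\cO(u_{1},-u_{1})\boxtimes\dotsb\boxtimes\cO(u_{m},-u_{m})
\boxtimes\cO_{Z}(k)\boxtimes\cO(-(d+1)k)
\]
on $S$, so that $L^{\lambda}\otimes_{\cO_{S}}L^{\mu}=L^{\lambda+\mu}$.

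\begin{lemma}\label{lbase}
Let $\lambda=(u,k)$ with $k\geq 0$. Then every $H^{j}(S;L^{\lambda})$ is a free
$\Lambda$-module. For $d<j<3d$ it is zero, with the single exception
$H^{2d}(S;L^{(0,1)})\cong\Lambda$.
\end{lemma}

\begin{proof}
We use the cohomology of line bundles on projective space \cite[III.5.1]{Ha},
which is free over $\Lambda$. From the sequence
$0\to\cO(k-e)\to\cO(k)\to\cO_{Z}(k)\to 0$ on $\bP^{d+1}$, the cohomology of
$\cO_{Z}(k)$ lies in degrees $0$ and $d$. In degree $0$ it is free, since the
Fermat polynomial is monic in each variable. In degree $d$ it is
$H^{d+1}(\bP^{d+1};\cO(k-d-3))$, which has rank one for $k=1$ and vanishes for
$k\geq 2$.

On $\bP^{d}$, the cohomology of $\cO(-(d+1)k)$ lies in degree $0$ for $k=0$ and
in degree $d$ for $k\geq 1$; it has rank one for $k=1$. On
$\bP^{3d}\times\bP^{3d}$, the cohomology of $\cO(i,-i)$ is $\Lambda$ in degree
$0$ if $i=0$, and vanishes outside degree $3d$ if $i\neq 0$.

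The K\"unneth formula now shows that $H^{j}(S;L^{\lambda})$ is free, and that it
can be nonzero only in the following cases:
\[
\begin{array}{c|c|c|c|c}
\lambda & u\neq 0 & (0,0) & (0,1) & (0,k),\ k\geq 2\\ \hline
j & j\geq 3d & 0,\ d & d,\ 2d & d
\end{array}
\]
The group in degree $2d$ has rank one.
\end{proof}

\subsection{The scheme $Y$}\label{sscheme}
Choose a finite affine open cover $\{S_{\alpha}\}$ of $S$, together with
trivializations over it of the $m+1$ line bundles $L^{\lambda}$ corresponding to
the standard basis of $\bZ^{m}\times\bZ$. Their transition functions form a
$G$-valued cocycle. Use it to glue the schemes $S_{\alpha}\times\Wb$ into a fiber
bundle $Y\to S$.

Each $G$-stable open set $W'\subseteq\Wb$ determines an open set
$Y(W')\subseteq Y$. We normalize the gluing so that, for affine $W'$,
\begin{equation}\label{etwist}
Y(W')=\Spec_{S}\Bigl(\,\bigoplus_{\lambda}
\cO(W')_{\lambda}\otimes_{\Lambda}L^{\lambda}\Bigr).
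\end{equation}
Set $U_{b}:=Y(W^{b})$.

The scheme $Y$ is smooth, since $S$ and $\Wb$ are. It is also projective.
Indeed, $B$ has an equivariant very ample line bundle, and the twist of
$\cV\oplus\cO_{B}$ by a high power of it is generated by finitely many
homogeneous global sections. Together with the Segre embedding, this gives a
$G$-equivariant closed immersion of $\Wb$ into $\Proj\Sym\Theta$, for a
finitely generated free graded $\Lambda$-module
$\Theta=\bigoplus\Theta_{\lambda}$. So $Y$ is closed in the projective bundle
$\Proj_{S}\Sym(\bigoplus\Theta_{\lambda}\otimes_{\Lambda}L^{\lambda})$ over the
projective scheme $S$.

\begin{thm}\label{tgeom}
Let $(V_{x})_{x\in Q}$ be an arrangement and let $c\geq 0$. For every
sufficiently large $e$ there are a smooth projective scheme $Y$ over
$\Lambda=\bZ[1/e]$ and open subsets $U_{x}$, with $U_{x}\supseteq U_{x'}$ for
$x\leq x'$, such that for $d=e-3$ and every abelian group $A$:
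\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $H^{2d}(U_{x};A\otimes\cO_{Y})\cong A\otimes\Lambda\otimes V_{x}$,
naturally in $A$ and $x$;
\item $H^{s}(U_{x};A\otimes\cO_{Y})=0$ for $0<|s-2d|\leq c$.
\end{enumerate}
\end{thm}

\begin{proof}
By \S\ref{sbool} it suffices to treat $\hat{Q}$. Take $d>\nu+c$, and let $Y$ and
$U_{b}$ be as in \S\ref{sscheme}. The set $U_{b}$ has two covers: one by the
$Y(W_{\gamma})$, where $\gamma$ has least element $b$, and one by the preimages
of the $S_{\alpha}$. Any intersection involving members of both covers is
affine, so the double \v{C}ech complex computes
$H^{\ast}(U_{b};A\otimes\cO_{Y})$. By \eqref{etwist}, this complex is
\[
\bigoplus_{\lambda}\ \bigl(A\otimes\Cc(b)_{\lambda}\bigr)\otimes_{\Lambda}
\Cc(\{S_{\alpha}\};L^{\lambda}),
\]
and only weights with $k\geq 0$ occur.

The last factor is a bounded complex of flat $\Lambda$-modules with free
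cohomology. It therefore receives a quasi-isomorphism from its cohomology, and
this remains a quasi-isomorphism after tensoring with any bounded complex. Thus
\[
H^{s}(U_{b};A\otimes\cO_{Y})\cong\bigoplus_{\lambda}\ \bigoplus_{i+j=s}
H^{i}\bigl(A\otimes\Cc(b)_{\lambda}\bigr)\otimes_{\Lambda}H^{j}(S;L^{\lambda}).
\]
Suppose $|s-2d|\leq c$. In a nonzero summand we have $0\leq i\leq\nu$, and so
$d<j<3d$. Lemma \ref{lbase} then forces $\lambda=(0,1)$ and $j=2d$. By Lemma
\ref{lcech} we must have $i=0$, and the summand is
$A\otimes\Lambda\otimes V_{b}$.

It remains to check naturality. The elements of $V_{b}$ are functions of weight
$(0,1)$ on $W^{b}$. They define a map from $V_{b}\otimes L^{(0,1)}$ to the direct
image of $\cO_{U_{b}}$ on $S$, which is compatible with restriction from $U_{b}$
to $U_{b'}$. The isomorphism just found is the induced map
\[
A\otimes V_{b}\otimes H^{2d}(S;L^{(0,1)})\longrightarrow
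H^{2d}(U_{b};A\otimes\cO_{Y}).
\]
This is natural in $A$ and $b$, and we fix once and for all a generator of
$H^{2d}(S;L^{(0,1)})$.
\end{proof}

%
%
\section{The spectra that glue}
\label{cglue}

Given a realization of $E\otimes\cO_{Y}$, we shall truncate it, take its
sections over the sets $U_{x}$, and truncate again. The first truncation keeps
distant cohomological degrees from contributing to the same homotopy group, as
they would if $E$ were periodic.

\subsection{Sections over open sets}\label{sdesc}
Let $Y$ and $(U_{x})_{x\in Q}$ be as in Theorem \ref{tgeom}. Choose a finite set
$\cU$ of affine open subsets of $Y$, closed under intersection, such that each
$U_{x}$ is the union of the members of
$\cU_{x}:=\{U\in\cU: U\subseteq U_{x}\}$.

For a quasi-coherent sheaf, the canonical map from its cohomology on $U_{x}$ to
the derived limits of its sections over $\cU_{x}^{\op}$ is an isomorphism. To
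see this, send each nonempty subset of $\cU_{x}$ to its intersection. This is a
homotopy initial functor to $\cU_{x}^{\op}$, since its comma category at $U$ is
the contractible poset of nonempty subsets of
$\{U'\in\cU_{x}: U'\supseteq U\}$. So the derived limits are computed by the
\v{C}ech complex of the affine cover $\cU_{x}$.

Now let $\cE'$ be a realization of $E'\otimes\cO_{Y}$ on $\cU^{\op}$, for some
spectrum $E'$. Then
\[
\Gamma(x):=\Sigma^{2d}\holim_{\cU_{x}^{\op}}\cE'
\]
defines a functor $\Gamma:Q\to\Sp$. Smashing with a finite spectrum $F$ commutes
with homotopy limits. The spectral sequence of a homotopy limit
\cite[XI, \S 7]{BK} therefore takes the form
\begin{equation}\label{edesc}
E_{2}^{s,t}=H^{s}\bigl(U_{x};E'_{t}(F)\otimes\cO_{Y}\bigr)\ \Longrightarrow\
\Gamma(x)_{t-s+2d}(F).
\end{equation}
It is natural in $x$ and $F$, and converges strongly since $\cU_{x}$ is a finite
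poset.

\begin{thm}\label{tmain}
Let $w\geq 0$. For every sufficiently large $e$ there is a smooth projective
$\bZ[1/e]$-scheme $Y(w,e)$ with the following property. If a spectrum $E$ glues
over $Y(w,e)$, then $E_{\ast}(f)\otimes\bZ[1/e]=0$ for every homologically null
map $f$ between finite spectra with cells in dimensions $0,\dotsc,w$.
\end{thm}

\begin{proof}
Let $P$, $M$ and $y_{0}$ be as in \S\ref{sdiag}. Apply Theorem \ref{tgeom}, with
$c:=2w+1$, to the arrangement on $Q:=P\times\{0<1\}$ given by Lemma \ref{larr}.
Let $Y=Y(w,e)$ be the resulting scheme.

Suppose $\cE$ realizes $E\otimes\cO_{Y}$. All shifts of $E$ then glue over $Y$
as well, so it suffices to show that $E_{w}(f)\otimes\Lambda=0$. By Corollary
\ref{ctrunc}, $\cE':=\tau_{[0,w]}\cE$ realizes $E'\otimes\cO_{Y}$, where
$E':=\tau_{[0,w]}E$. Form $\Gamma$ as in \S\ref{sdesc}.

Let $F$ be any finite spectrum with cells in dimensions $0,\dotsc,w$. Then
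$E'_{t}(F)=0$ unless $0\leq t\leq 2w$. If $t$ is in this range and
$-1\leq t-s+2d\leq w+1$, then $|s-2d|\leq c$. So by Theorem \ref{tgeom}(ii), in
total degrees $-1,\dotsc,w+1$ the spectral sequence \eqref{edesc} is
concentrated on the line $s=2d$. In total degrees $0,\dotsc,w$ there are
consequently no differentials, entering or leaving, and no extension problems.
Theorem \ref{tgeom}(i) now gives
\begin{equation}\label{ewindow}
\Gamma(x)_{t}(F)\cong E'_{t}(F)\otimes\Lambda\otimes V_{x}
\qquad(0\leq t\leq w),
\end{equation}
naturally in $x$ and $F$.

Set $\Gamma':=\tau_{[0,w]}\Gamma$, and define $X:P\to\Sp$ by the cofibration
sequences
\[
\Gamma'(y,0)\longrightarrow\Gamma'(y,1)\longrightarrow X(y).
\]
Put $A_{t}:=\pi_{t}E'\otimes\Lambda$. Taking $F=\bS$ in \eqref{ewindow}, we find
$\pi_{t}\Gamma'(x)\cong A_{t}\otimes V_{x}$ for all $t$. Each inclusion
$V_{(y,0)}\subseteq V_{(y,1)}$ is split, so $\pi_{t}X\cong A_{t}\otimes M$ as
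diagrams. By Proposition \ref{ptest}, $X(y_{0})$ is a retract of an
$\HZ$-module. Hence $X(y_{0})_{w}(f)=0$, by Fact \ref{fnull}(i).

On the other hand, applying Lemma \ref{lmiddle} to both sides of
\eqref{ewindow}, we obtain natural isomorphisms
\[
\Gamma'(x)_{w}(F)\cong E_{w}(F)\otimes\Lambda\otimes V_{x}.
\]
Since $M(y_{0})=\bZ$, the cokernel of
$\Gamma'(y_{0},0)_{w}(F)\to\Gamma'(y_{0},1)_{w}(F)$ is
$E_{w}(F)\otimes\Lambda$. This cokernel is a subgroup of $X(y_{0})_{w}(F)$,
naturally in $F$. Therefore $E_{w}(f)\otimes\Lambda=0$.
\end{proof}

\begin{remark}
The proof uses the realization only on the finite poset $\cU$, which can be
chosen independently of $E$.
\end{remark}

\begin{thm}\label{tgem}
For any spectrum $E$, the following are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $E$ is a GEM.
\item $E\otimes M$ has a realization for every diagram $M$ of torsion-free
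abelian groups.
\item $E$ glues over every smooth projective $\bZ[1/e]$-scheme, for all
$e\geq 1$.
\end{enumerate}
\end{thm}

\begin{proof}
By Example \ref{egem}, (a) implies (b), and (c) is a special case of (b).

Assume (c). Let $f$ be homologically null. After suspending, we may assume that
its source and target have cells in dimensions $0,\dotsc,w$ for some $w$. By
Theorem \ref{tmain}, for large $e$ the image of $E_{\ast}(f)$ vanishes on
inverting $e$, and also on inverting $e+1$. So $E_{\ast}(f)=0$. By Fact
\ref{fnull}(ii), the Hurewicz map $E_{\ast}(F)\to(\HZ\wedge E)_{\ast}(F)$ is
then injective for every finite $F$.

Take $F=\bS$ and $F=\bS/n$. Since $(\pi_{t}E)/n$ is a subgroup of
$E_{t}(\bS/n)$, we see that $h:\pi_{t}E\to H_{t}(E;\bZ)$ is injective, and
remains so modulo every $n$. In other words, $h$ is the inclusion of a pure
subgroup.

Suppose first that $E$ is bounded below. The cokernel of $h$ is a subgroup of
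$\pi_{t-1}(I\wedge E)$, where $I$ is the fiber of $\bS\to\HZ$. This group does
not change if we replace $I$ by $\tau_{\leq j}I$ for $j$ large. The latter
spectrum has finitely many nonzero homotopy groups, all finite, so its identity
map has finite order. Thus the cokernel of $h$ has bounded exponent.

A group of bounded exponent is a direct sum of cyclic groups, and a pure
subgroup with such a quotient is a direct summand
\cite[Thms.~17.2 and 28.2]{Fuc}. So $h$ has a retraction. By the universal
coefficient theorem, this retraction is induced by a map
$E\to\Sigma^{t}H\pi_{t}E$, which is then an isomorphism on $\pi_{t}$. Together
these maps form an equivalence from $E$ to
$\prod_{t}\Sigma^{t}H\pi_{t}E\simeq\bigvee_{t}\Sigma^{t}H\pi_{t}E$.

For general $E$, each $\tau_{\geq t}E$ satisfies (c) by Corollary \ref{ctrunc},
and so is a GEM. Hence for every $t$ there is a map
$\Sigma^{t}H\pi_{t}E\to\tau_{\geq t}E\to E$ inducing an isomorphism on
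$\pi_{t}$. The sum of these maps is an equivalence.
\end{proof}

%
%
\section{Applications}
\label{capp}

We now return to the questions of the Introduction.

\subsection{Landweber exact theories}\label{sland}
We recall the following from \cite[\S\S 2--3]{Go}. A flat map $\Spec R\to\Mfg$
determines a homology theory $E(R)_{\ast}$, functorially in the flat map. It is
represented by a homotopy commutative ring spectrum with
$\pi_{2j}E(R)=\omega^{\otimes j}$ and no odd homotopy, where $\omega$ is the
$R$-module of invariant differentials. For a flat $R$-algebra $R'$ there is a
natural isomorphism
\begin{equation}\label{ebase}
E(R')_{\ast}(F)\cong E(R)_{\ast}(F)\otimes_{R}R'.
\end{equation}

Fix a prime $p$, put $q:=2p-2$, and let $v_{1}\in\pi_{q}MU$ be the coefficient of
$x^{p}$ in the $p$-series of the universal formal group law. Since $E(R)$ is
even, it receives a ring map from $MU$. Flatness implies that $v_{1}$ acts
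injectively on $\pi_{\ast}E(R)/p$. In particular, if $R/p\neq 0$, then the image
of $v_{1}$ in $\pi_{q}E(R)/p$ is nonzero.

\begin{prop}\label{pvone}
There are an integer $e$ prime to $p$ and a smooth projective $\bZ[1/e]$-scheme
$Y_{p}$ such that a spectrum $E$ does not glue over $Y_{p}$ whenever some map of
spectra $MU\to E$ takes $v_{1}$ to a nonzero element of $(\pi_{q}E)/p$.
\end{prop}

\begin{proof}
Let $\bar{v}_{1}\in MU_{q}(\bS/p)$ be the reduction of $v_{1}$. Its Hurewicz
image in $H_{q}(MU;\bF_{p})$ is zero, because over $H_{\ast}(MU;\bF_{p})$ the
universal formal group law is isomorphic to the additive one. By Fact
\ref{fnull}(ii), $\bar{v}_{1}$ is in the image of $MU_{q}(f)$ for a
homologically null map $f:F\to\bS/p$. Choose $w$ so that a suspension of $f$ is
a map between spectra with cells in dimensions $0,\dotsc,w$. Let
$Y_{p}:=Y(w,e)$, for a large $e$ prime to $p$.

If $E$ is as in the statement, the image of $\bar{v}_{1}$ in $E_{q}(\bS/p)$ has
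order $p$, and lies in the image of $E_{q}(f)$. So
$E_{\ast}(f)\otimes\bZ[1/e]\neq 0$, and Theorem \ref{tmain} applies.
\end{proof}

\begin{thm}\label{tland}
Let $\Spec R\to\Mfg$ be flat, with $R/p\neq 0$. Then the presheaf of Landweber
exact homology theories on the affine open subsets of $Y_{p}\times\Spec R$ is
not represented by a presheaf of spectra.
\end{thm}

\begin{proof}
Restrict such a presheaf to the sets $U\times\Spec R$, with $U\subseteq Y_{p}$
affine open. By \eqref{ebase}, applied to $R'=R\otimes\cO(U)$, the result would
realize $E(R)\otimes\cO_{Y_{p}}$. This contradicts Proposition \ref{pvone}.
\end{proof}

\begin{cor}\label{csite}
Let $\cM$ be an algebraic stack with a flat map to $\Mfg$. The presheaf of
Landweber exact homology theories on the affine schemes smooth over $\cM$ is
represented by a presheaf of spectra if and only if every prime is invertible on
$\cM$. In particular, there is no such presheaf of spectra on the smooth site of
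$\Mell$, or on the flat site of $\Mfg$.
\end{cor}

\begin{proof}
If $p$ is not invertible on $\cM$, choose a smooth map $\Spec R\to\cM$ with
$R/p\neq 0$. The affine open subsets of $Y_{p}\times\Spec R$ are smooth over
$\cM$, so Theorem \ref{tland} applies.

If every prime is invertible, all the theories are rational. Then
$E(R)_{\ast}(F)\cong\pi_{\ast}F\otimes\pi_{\ast}E(R)$ naturally in $F$ and $R$,
so the presheaf $\bigvee_{j}\Sigma^{2j}H(\omega^{\otimes j})$ represents them.

For the last statement, note that $\Mell$ is flat over $\Mfg$, and that a
presheaf on the flat site of $\Mfg$ would restrict to the smooth site of
$\Mell$.
\end{proof}

\subsection{Lifting structure sheaves}\label{slift}
Let $E$ be an associative ring spectrum and $Y$ a scheme flat over $\bZ$. By a
\emph{flat lift} of $\cO_{Y}$ to $E$ we mean a presheaf $\cE$ of left
$E$-modules on the affine open subsets of $Y$, together with an isomorphism
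$\pi_{\ast}\cE\cong\pi_{\ast}E\otimes\cO_{Y}$ of presheaves of
$\pi_{\ast}E$-modules. For $E=\bS$ this is a presheaf of Moore spectra for
$\cO_{Y}$.

\begin{cor}
If the underlying spectrum of $E$ is not a GEM, then for some $e$ there is a
smooth projective $\bZ[1/e]$-scheme whose structure sheaf has no flat lift to
$E$.
\end{cor}

\begin{proof}
For a flat lift $\cE$, the natural map
$\pi_{\ast}(F\wedge E)\otimes_{\pi_{\ast}E}\pi_{\ast}\cE\to
\pi_{\ast}(F\wedge\cE)$ is a map of homology theories, by flatness. It is an
isomorphism for $F=\bS$, and so for all finite $F$. Thus $\cE$ realizes
$E\otimes\cO_{Y}$. Now apply Theorem \ref{tgem}.
\end{proof}

This applies to the sphere spectrum, and to the Morava $K$-theories $K(n)$ with
$0<n<\infty$. For $MU$, $ku$, $BP$ and $BP\langle n\rangle$ with $n\geq 1$, the
single scheme $Y_{p}$ of Proposition \ref{pvone} will do.

\begin{remark}
The schemes $Y(w,e)$ have very large dimension, and we have not tried to
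minimize it. We do not know the least dimension of a smooth scheme over which
$KU$ fails to glue, nor whether such a scheme can be affine.
\end{remark}

\end{document}
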